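\documentclass[a4paper]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\AdS}{\mathrm{AdS}}
\newcommand{\dS}{\mathrm{dS}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\lcm}{lcm}
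\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Folded cone-manifolds and anti-de Sitter geometry]{Folded cone-manifolds and exotic anti-de Sitter spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Monclair, Schlenker and Tholozan proved that a Gromov--Thurston manifold with cone angle larger than $2\pi$ is a Cauchy hypersurface in a quasifuchsian anti-de Sitter (AdS) spacetime. We remove the hypothesis on the angle. Every Gromov--Thurston manifold with at least four pieces is isometric to a Cauchy hypersurface in a globally hyperbolic AdS spacetime, which is quasifuchsian as soon as there are at least six pieces.

We then treat dimension $3+1$, where it was not known whether every quasifuchsian AdS spacetime is a deformation of a Fuchsian one. We show that this is false, even up to finite covers. More precisely, there are closed hyperbolic $3$-manifolds $M$ for which the space of quasifuchsian AdS structures on $M\times\R$ has arbitrarily many connected components, and these components remain distinct in every finite cover.
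\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The simplest globally hyperbolic maximal Cauchy compact (GHMC) anti-de Sitter spacetimes are the \emph{Fuchsian} ones, which contain a closed totally geodesic Cauchy hypersurface. Question 5.2 of the survey \cite{survey} asks whether every GHMC AdS spacetime of dimension $d+1$ can be deformed to a Fuchsian one, or to one associated with a lattice in a product $\mathrm O(p,1)\times\mathrm O(d-p,1)$. For $d=2$ the answer is positive, by the work of Mess \cite{mess}.

Lee and Marquis \cite{LM} gave counterexamples for $4\le d\le 8$, using Coxeter groups. Monclair, Schlenker and Tholozan \cite{MST} gave counterexamples for all $d\geq4$. Their main theorem realizes each Gromov--Thurston cone-manifold \cite{GT} \emph{with cone angle larger than $2\pi$} as the future boundary of the convex core of a quasifuchsian AdS spacetime. In both works the obstruction is topological, since the Cauchy hypersurfaces are not locally symmetric. For $d=3$ the examples of \cite{MST} do deform to Fuchsian spacetimes, and Section 6 of that paper points out that the question, referred to there as Barbot's conjecture, remains open in this dimension.

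We extend the main theorem of \cite{MST} in these two respects. We treat all cone angles, and we produce spacetimes of dimension $3+1$ that cannot be deformed to Fuchsian ones.

\subsection{AdS structures for all cone angles}

A Gromov--Thurston cone-manifold consists of $2k$ copies of a hyperbolic manifold with a corner of angle $\pi/n$, arranged cyclically around the corner (see Section \ref{sc:background}). Its cone angle is $2\pi k/n$. A GHMC AdS spacetime is \emph{quasifuchsian} if it contains a convex Cauchy hypersurface.

\begin{theorem}\label{tm:angles}
Let $M$ be a Gromov--Thurston cone-manifold of dimension $d\geq3$ with $2k\geq4$ pieces and arbitrary cone angle. There is a $(2k-3)$-parameter family of GHMC AdS spacetimes of dimension $d+1$ containing a Cauchy hypersurface isometric to $M$.

If $k\geq3$, these spacetimes are quasifuchsian. If $k=2$, they are quasifuchsian unless $\pi_1(M)$ contains $\Z^2$, in which case no quasifuchsian AdS spacetime is homeomorphic to $M\times\R$.
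\end{theorem}

The case $k>n$ is that of \cite[Theorems 1.1 and 1.2]{MST}. When $k<n$ we use the same folding construction, but fold alternately towards the future and towards the past. The hypersurface is then not convex. This is unavoidable, since the boundary of the convex core is locally $\mathrm{CAT}(-1)$ \cite[Section 8]{BM}. We make no assumption on the injectivity radius of the singular locus. The theorem fails for $k=1$ (Remark \ref{rk:sharp}).

By the results of \cite{BM,GGKW}, the following consequences, drawn in \cite{MST} for angles larger than $2\pi$, hold for all angles.

\begin{cor}
Let $M$ be a Gromov--Thurston manifold of dimension $d\geq3$ with at least six pieces. Then $\pi_1(M)$ has a faithful $P_1$-Anosov representation in $\mathrm O(d,2)$. If $d$ is even, $\pi_1(M)$ acts properly discontinuously and cocompactly on $\mathrm O(d,2)/\mathrm U(d/2,1)$.
\end{cor}

\begin{remark}
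For angles smaller than $2\pi$, the geometric structures previously considered are convex projective \cite{kapovich} or conformally flat \cite{GT,MST}. Changing a dihedral angle by moving two walls in an additional dimension goes back to \cite[\S3.7]{GT}; see also \cite{douba}.
\end{remark}

\subsection{Exotic spacetimes in dimension $3+1$}

Our second result is the following.

\begin{theorem}\label{tm:exotic}
For every $q\geq1$ there exist a closed hyperbolic $3$-manifold $M$ and quasifuchsian AdS spacetimes $N_0,\dots,N_q$ homeomorphic to $M\times\R$, with holonomies $\rho_0,\dots,\rho_q$, such that:
\begin{enumerate}
\item $N_0$ is Fuchsian, and for $j\geq1$ the future boundary of the convex core of $N_j$ is a hyperbolic cone-manifold with cone angle larger than $2\pi$;
\item for every finite index subgroup $\Gamma\subset\pi_1(M)$ and every $n\geq5$, the restrictions of $\rho_0,\dots,\rho_q$ to $\Gamma$ lie in pairwise distinct connected components of $\Hom(\Gamma,\GL(n,\C))$.
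\end{enumerate}
\end{theorem}

Here $\SO_\circ(3,2)\subset\GL(5,\C)\subset\GL(n,\C)$ in the standard way. By Mostow rigidity, all Fuchsian holonomies of $\Gamma$ are conjugate in $\GL(5,\C)$. We therefore obtain:

\begin{cor}
There are quasifuchsian AdS spacetimes of dimension $3+1$ no finite cover of which can be deformed to a Fuchsian spacetime. The number of connected components of the space of quasifuchsian AdS structures on $M\times\R$ is unbounded as $M$ ranges over closed hyperbolic $3$-manifolds.
\end{cor}

Together with \cite{LM,MST}, this answers Question 5.2 of \cite{survey} negatively in every dimension $d+1\geq4$. Theorem \ref{tm:exotic} also shows that the higher higher Teichm\"uller spaces of Beyrer and Kassel \cite{BK} in $\SO(3,l)$, $l\geq2$, can have arbitrarily many components for a hyperbolic $3$-manifold group. We do not know whether a closed \emph{hyperbolic} manifold of dimension $d\geq4$ can have a component without Fuchsian structures.

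Let us describe the idea. In a Gromov--Thurston $3$-manifold the pieces are exchanged by reflections, so the walls stay totally geodesic when the cone angle is brought back to $2\pi$. We use instead a piece without mirror symmetry. Its two faces are shifted along the corner by an amount which depends on the angle. The walls close up only for isolated values of the angle, and at such a value we can fold the cone-manifold into $\AdS^4$. To separate the resulting representation from the Fuchsian one, we find an automorphism of $\C$ which keeps the first one real and sends the second one to a representation of nonzero volume.

\begin{remark}
The closest earlier results we know are the following. Lee and Marquis \cite{LM} found Coxeter groups, in dimension $d\geq4$, whose space of quasifuchsian AdS representations is disconnected. Ballas, Danciger, Lee and Marquis have announced \cite{BDLM} that Dehn filling produces convex projective structures on closed hyperbolic $3$-manifolds which are not deformations of the hyperbolic structure. The idea of looking for new components among Dehn fillings appears there. Volumes of Galois conjugates, and their relation with the action of complex conjugation on trace fields, were studied by Neumann and Yang \cite{NY}. Secondary invariants and Galois conjugation were used to separate components of representation varieties by Kuessner \cite{kuessner}, among others.
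\end{remark}

\subsection{Outline of the paper}

Section \ref{sc:background} contains background material. Section \ref{sc:folding} describes the polygons we need and the folding construction, and Section \ref{sc:GT} proves Theorem \ref{tm:angles}. In Section \ref{sc:twisted} we construct $3$-orbifolds which carry both a hyperbolic metric and a cone metric with totally geodesic walls. Section \ref{sc:galois} contains the arithmetic argument, and Section \ref{sc:exotic} proves Theorem \ref{tm:exotic}.

\section{Gromov--Thurston manifolds and globally hyperbolic AdS manifolds}\label{sc:background}

\subsection{Gromov--Thurston manifolds}

Let $V$ be a compact connected oriented hyperbolic $d$-manifold whose boundary consists of two connected totally geodesic faces $H_1,H_2$, meeting along a connected submanifold $S$ at an angle $\pi/n$, $n\geq2$. Such manifolds are obtained in \cite{GT} as fundamental domains for dihedral groups of isometries of closed hyperbolic manifolds.

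The \emph{Gromov--Thurston manifold with $2k$ pieces} is the union of $2k$ copies $V_1,\dots,V_{2k}$ of $V$, placed cyclically around $S$. Consecutive copies are glued by the identity, alternately along $H_1$ and along $H_2$. This is the manifold denoted by $M^{k/n}$ in \cite[Section 2]{MST}. The dihedral group of order $2k$ acts on it with fundamental domain $V$.

\subsection{Spacelike AdS structures}

Let $\R^{d,2}$ carry the form $\mathbf q(x)=x_1^2+\dots+x_d^2-x_{d+1}^2-x_{d+2}^2$, and let $\AdS^{d+1}=\{\mathbf q=-1\}$. A locally Lipschitz map $\iota$ from a $d$-manifold to $\AdS^{d+1}$ is a \emph{spacelike immersion} if, locally,
\[\langle\iota(p),\iota(p')\rangle\le-1-c\,\mathrm{dist}(p,p')^2\]
for some $c>0$. A \emph{spacelike AdS structure} is an atlas of spacelike immersions which differ on overlaps by elements of $\SO_\circ(d,2)$. It has a holonomy representation. We use the following facts from \cite[Sections 3.4--3.7]{MST}, where they are derived from \cite{mess,BM,barbot}.

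\begin{theorem}\label{tm:background}
Let $M$ be a closed $d$-manifold with a spacelike AdS structure.
\begin{enumerate}
\item The charts embed $M$ as a Cauchy hypersurface in a GHMC AdS spacetime $N$ with the same holonomy.
\item A GHMC AdS spacetime is quasifuchsian if and only if its fundamental group is Gromov hyperbolic.
\item Suppose that the charts are locally past-convex, and that each point of $M$ is interior to a geodesic segment of $N$ contained in $M$. Then $N$ is quasifuchsian and $M$ is the future boundary of its convex core.
\end{enumerate}
\end{theorem}

\section{De Sitter polygons and folded hypersurfaces}\label{sc:folding}

\subsection{Spacelike polygons}

Let $\dS^2$ be the set of unit spacelike vectors in $\R^{2,1}$. A \emph{spacelike polygon} is a cyclic sequence of points $v_i\in\dS^2$, joined by spacelike segments of length in $(0,\pi)$, such that the resulting curve projects to a curve in $\R^2$ turning monotonically once around the origin. The cone over such a polygon is the graph of a continuous function $\psi:\R^2\to\R$ which is linear on each sector, with gradient of norm less than $1$.

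The \emph{angle} $t_i\in\R$ at $v_i$ is the hyperbolic angle between the future unit normals of the two adjacent sectors. It is counted positively when $\psi$ is concave there. Side lengths and angles determine the polygon up to isometry.

\begin{lemma}\label{lm:regular}
Let $s\geq3$ and $2\pi/s<\phi<\pi$. There is a spacelike $s$-gon with all sides of length $\phi$ and all angles equal to the number $t>0$ defined by
\begin{equation}\label{eq:t}
\cosh(t/2)\cos(\phi/2)=\cos(\pi/s).
\end{equation}
\end{lemma}

\begin{proof}
Take $v_j=(\cosh h\cos\frac{2\pi j}s,\ \cosh h\sin\frac{2\pi j}s,\ -\sinh h)$, where $h>0$ and $\cosh h\,\sin(\pi/s)=\sin(\phi/2)$. Then $\langle v_j,v_{j+1}\rangle=\cos\phi$ and $\psi$ is concave. The gradients of $\psi$ have norm $\kappa=\tanh h/\cos(\pi/s)$, and consecutive gradients make an angle $2\pi/s$. Hence $\cosh t=(1-\kappa^2\cos\frac{2\pi}s)/(1-\kappa^2)$, which gives \eqref{eq:t}.
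\end{proof}

\begin{lemma}\label{lm:polygons}
Let $k,n\geq2$. The spacelike $2k$-gons with sides of length $\pi/n$ which are not contained in a geodesic form, modulo $\SO_\circ(2,1)$, a non-empty manifold of dimension $2k-3$.
\end{lemma}

\begin{proof}
For $k>n$, existence follows from Lemma \ref{lm:regular}. Set $\theta_j=j\pi/k$. For $k<n$, take the zigzag polygon
\[v_j=\big(\cosh h\cos\theta_j,\ \cosh h\sin\theta_j,\ (-1)^j\sinh h\big),\qquad \cosh h=\frac{\cos(\pi/2n)}{\cos(\pi/2k)}>1 .\]
Indeed $\langle v_j,v_{j+1}\rangle=\cosh^2h\,(1+\cos\frac\pi k)-1=\cos\frac\pi n$. For $k=n$, take $v_j=(\cos\theta_j,\ \cosh h\sin\theta_j,\ \sinh h\,|\sin\theta_j|)$ with $h\neq0$.

The polygons in question form an open subset of a level set of the $4k$ functions $\langle v_i,v_i\rangle$, $\langle v_i,v_{i+1}\rangle$ on $(\R^{2,1})^{2k}$. A linear relation between their differentials reads
\[\lambda_iv_i+\omega_iv_{i+1}+\omega_{i-1}v_{i-1}=0\qquad\text{for all }i.\]
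Some triple $v_{i-1},v_i,v_{i+1}$ is linearly independent, so $\omega_i=0$ for some $i$. Since two consecutive vertices are independent, all the coefficients then vanish by induction. So the level set is smooth of dimension $2k$ at these points, and $\SO_\circ(2,1)$ acts freely and properly on the polygons.
\end{proof}

\subsection{Folding along walls}

Let $M$ be a closed oriented hyperbolic cone-manifold of dimension $d\geq3$, smooth outside a closed totally geodesic submanifold $S$ of codimension $2$.

\begin{defi}
A \emph{system of walls} is a closed totally geodesic hypersurface of $M\setminus S$ which, near each point of $S$, is a finite union of half-hyperplanes bounded by $S$. Its components are the \emph{walls}. A \emph{folding} assigns a real number $t_H$ to each wall $H$ so that, at each point of $S$, the angles between consecutive half-hyperplanes and the numbers $t_H$ are the side lengths and the angles of a spacelike polygon.
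\end{defi}

The next proposition is the construction of \cite[Section 5]{MST}. We include the proof because we need it without symmetry or convexity.

\begin{prop}\label{pr:folding}
A folding determines a spacelike AdS structure on $M$ inducing the cone metric. If $t_H\geq0$ for all $H$, then $M$ is the future boundary of the convex core of a quasifuchsian AdS spacetime.
\end{prop}

\begin{proof}
For $\psi$ as above, consider
\[\mathcal H_\psi=\{x\in\AdS^{d+1}\mid x_{d+1}=\psi(x_1,x_2),\ x_{d+2}>0\},\]
with coordinates $x_1,\dots,x_d$. The function $\psi$ is $\kappa$-Lipschitz for some $\kappa<1$. On a small neighbourhood of the origin, $x_{d+2}$ is $\epsilon$-Lipschitz with $\kappa^2+\epsilon^2<1$. There we have
\[-2-2\langle x,x'\rangle=\mathbf q(x-x')\geq(1-\kappa^2-\epsilon^2)\textstyle\sum_{i\le d}(x_i-x_i')^2,\]
so this neighbourhood is spacelike. The hypersurface $\mathcal H_\psi$ is a union of totally geodesic hyperbolic wedges around a copy of $\HH^{d-2}$. The angles of the wedges are the side lengths of the polygon, and adjacent wedges meet at the angles $t_i$.

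At a point of $S$, take as a chart an orientation preserving isometry onto a neighbourhood of the origin in $\mathcal H_\psi$, sending sectors to the corresponding wedges. At a point of a wall $H$ use $\psi=-\tanh(t_H/2)|x_1|$, and elsewhere use $\psi=0$. On a small ball, two such charts agree up to an element of $\SO_\circ(d,2)$ on one sector. They then agree on the adjacent sectors, since the angles along the walls are prescribed, and hence on the whole ball. So the charts form a spacelike AdS structure.

If all $t_H$ are non-negative, the functions $\psi$ are concave and the charts are locally past-convex. All strata are totally geodesic of dimension at least $d-2\geq1$, so Theorem \ref{tm:background}(3) applies.
\end{proof}

The holonomy $\rho$ of this structure is given by the usual bending formula \cite{JM}. Write $\R^{d,2}=\R^{d,1}\oplus\R\mathbf e$. For a unit spacelike vector $\nu\in\R^{d,1}$, let $R(\nu,t)$ be the hyperbolic rotation of parameter $t$ in the plane spanned by $\nu$ and $\mathbf e$. Let $\rho^c:\pi_1(M\setminus S)\to\SO_\circ(d,1)$ be the holonomy of the cone metric. If a loop $\alpha$ in $M\setminus S$ successively crosses walls with parameters $t_1,\dots,t_l$, then
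\begin{equation}\label{eq:bending}
\rho(\alpha)=R(\nu_1,t_1)\cdots R(\nu_l,t_l)\,\rho^c(\alpha),
\end{equation}
where the $\nu_i$ are suitably oriented unit normals to the developed walls.

\section{Geometrization of Gromov--Thurston manifolds}\label{sc:GT}

In this section $M$ is a Gromov--Thurston manifold with $2k\geq4$ pieces.

\subsection{Hyperbolicity of the fundamental group}

When $k<n$ the cone metric is not non-positively curved. We use instead the following combination theorem.

\begin{theorem}[Martin \cite{martin}]\label{tm:martin}
Let $G$ be the fundamental group of a non-positively curved simple complex of groups over a finite piecewise hyperbolic simplicial complex, with universal cover $\mathcal X$. Suppose that $\mathcal X$ is Gromov hyperbolic, that the local groups are hyperbolic, and that the local maps are quasiconvex embeddings. Suppose also that subsets of $\mathcal X$ with infinite pointwise stabilizer have uniformly bounded diameter. Then $G$ is hyperbolic.
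\end{theorem}

The universal cover $\widetilde V$ is a convex polyhedron in $\HH^d$ with faces of codimension at most $2$. Let $\mathcal G$ be the graph whose vertices are its facets and whose edges are its faces of codimension $2$. This graph is bipartite. It has no double edge, since the intersection of two facets is convex. Its girth is therefore at least $4$.

\begin{prop}\label{pr:hyperbolic}
If $k\geq3$, or if $\mathcal G$ has no cycle of length $4$, then $\pi_1(M)$ is Gromov hyperbolic. Otherwise $\pi_1(M)$ contains $\Z^2$.
\end{prop}

\begin{proof}
By van Kampen's theorem, $\pi_1(M)$ is the fundamental group of a $2k$-gon of groups. The vertex groups are the $\pi_1(V_i)$, the edge groups are the fundamental groups of the walls, and the face group is $\pi_1(S)$. These are torsion-free convex cocompact groups of isometries of $\HH^d$, so they are hyperbolic and the inclusions are quasiconvex. The link of each vertex in the local development is $\mathcal G$.

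If $k\geq3$, give the polygon the metric of a regular right-angled hyperbolic $2k$-gon. If $k=2$ and $\mathcal G$ has girth at least $6$, use a regular hyperbolic quadrilateral with angles $\pi/3$. In both cases the links have no cycle of length less than $2\pi$. So the polygon of groups is developable, with $\mathrm{CAT}(-1)$ universal cover $\mathcal X$ \cite[Theorem II.12.28]{BH}.

Let $\gamma\neq1$ fix a vertex of $\mathcal X$. Then $\gamma$ is a loxodromic isometry of the corresponding copy of $\widetilde V$. It fixes an edge at this vertex only if its axis lies in the corresponding facet. The axis lies in at most two facets, and if it lies in two, then it lies in their common face. So the fixed set of $\gamma$ in the link is empty, a vertex, or a single closed edge. The fixed set of $\gamma$ in $\mathcal X$ is a convex subcomplex, so it is a single closed cell. Theorem \ref{tm:martin} now applies to the barycentric subdivision.

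Finally suppose that $k=2$ and that $\mathcal G$ has a $4$-cycle. The polygon of groups is still developable, as one sees using a Euclidean square. The lifts to $\widetilde M$ of the elements of the dihedral group form a finite extension of $\pi_1(M)$. It contains the reflections in the facets of a copy of $\widetilde V$, and these generate the right-angled Coxeter group with commutation graph $\mathcal G$ \cite{davis}. A $4$-cycle in a bipartite graph has no diagonal. It thus gives a product of two infinite dihedral groups, so $\pi_1(M)$ contains $\Z^2$.
\end{proof}

\subsection{Construction of the spacetimes}

\begin{proof}[Proof of Theorem \ref{tm:angles}]
The $2k$ faces form a system of walls. Each polygon of Lemma \ref{lm:polygons} defines a folding, the $i$-th wall receiving the $i$-th angle $t_i$. By Proposition \ref{pr:folding} and Theorem \ref{tm:background}(1), it gives a GHMC AdS spacetime with a Cauchy hypersurface isometric to $M$. Its holonomy $\rho$ depends continuously on the polygon by \eqref{eq:bending}. The assertions on quasifuchsian spacetimes follow from Proposition \ref{pr:hyperbolic} and Theorem \ref{tm:background}(2).

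It remains to check that the $2k-3$ parameters are effective. The faces of $V$ are compact, of dimension at least $2$, with totally geodesic boundary. Each facet of $\widetilde V$ is therefore the convex hull of its limit set, and the limit set of $\pi_1(V)$ spans $\R^{d,1}$. It follows that the attracting eigenlines of $\rho(\pi_1(V_i))$ span the linear hyperplane in which $V_i$ is developed. So the conjugacy class of $\rho$ determines all the $|t_i|$, and the map from polygons to marked spacetimes is finite-to-one.
\end{proof}

\begin{remark}\label{rk:sharp}
The hypothesis $k\geq2$ cannot be dropped. Let $V$ be a handlebody of genus $2$, and let $S\subset\partial V$ be a separating curve at distance at least $3$ from all meridians in the curve complex. The double of $V\setminus S$ is hyperbolic by Thurston's theorem. Orbifold Dehn filling then gives $V$, for large $n$, a hyperbolic metric with totally geodesic faces meeting along $S$ at an angle $\pi/n$. The manifold with two pieces is the connected sum of two copies of $S^1\times S^2$. It is not aspherical, whereas Cauchy hypersurfaces of GHMC AdS spacetimes are.
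\end{remark}

\section{Twisted cone-manifolds in dimension 3}\label{sc:twisted}

\subsection{An orbifold with two cusps}

Let $\Sigma$ be the sphere with four cone points of orders $2,3,2,3$, with fundamental group
\[\pi_1(\Sigma)=\langle A,B,C,D\mid A^2=B^3=C^2=D^3=ABCD=1\rangle .\]
Set
\[X=AB,\qquad W=AC^{-1}BC,\qquad A_2=ACA^{-1}.\]
The generating system $(A_2,A,C^{-1}BC,D)$ is obtained from $(A,B,C,D)$ by two braid moves, and $A_2WD=1$. So both $X$ and $W$ are simple closed curves, and each of them cuts $\Sigma$ into two discs with cone points of orders $2$ and $3$. In the amalgam $\langle A,B\rangle*_{\langle X\rangle}\langle C,D\rangle$ the word $W$ is cyclically reduced of length $4$. The two curves are therefore not isotopic, so they fill $\Sigma$.

It follows that $\Sigma\times[0,1]$, pared along $X\times\{0\}$ and $W\times\{1\}$, is acylindrical. By Thurston's hyperbolization theorem for Haken orbifolds \cite[Chapter 8]{BP}, applied to the double, the complement of these two curves has a complete hyperbolic metric of finite volume with totally geodesic boundary. The boundary consists of four copies of the modular orbifold, which is rigid.

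Glue the two components of $(\Sigma\setminus X)\times\{0\}$ to each other by the isometry which reverses the boundary orientation, and do the same with $(\Sigma\setminus W)\times\{1\}$. We obtain an oriented hyperbolic $3$-orbifold $O$ with two torus cusps. It contains two disjoint, two-sided, non-separating totally geodesic copies of the modular orbifold. We call $T$ the one with peripheral curve $X$, and $P$ the one with peripheral curve $W$.

The group $\pi_1(O)$ is a double HNN extension of $\pi_1(\Sigma)$. The stable letter $\mu$ associated with $P$ can be chosen so that
\begin{equation}\label{eq:mu}
\mu A\mu^{-1}=A_2^{-1},\qquad \mu W\mu^{-1}=W .
\end{equation}
Then $(\mu,W)$ is a basis of the corresponding cusp group.

We recall the hyperbolic Dehn surgery theorem for $O$; see \cite{thurston,DM} and \cite[Appendix B]{BP}.

\begin{theorem}[Thurston]\label{tm:dehn}
There is a family of hyperbolic metrics $g(\ell',\ell)$ on $O$, for $(\ell',\ell)$ near $0$ in $\C^2$, with $g(0,0)$ complete, such that:
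\begin{enumerate}
\item the metrics vary continuously in the $C^\infty$ topology on a compact core, and their holonomies vary holomorphically;
\item the complex lengths of $X$, $W$ and $\mu$ are $\ell'$, $\ell$ and $\ell\,\tau(\ell',\ell)$, where $\tau$ is holomorphic and takes no real value;
\item if $\ell\neq0$, the corresponding end is the quotient by $\langle\mu,W\rangle$ of the universal cover of a punctured tube around a geodesic. If a primitive element of this group has complex length $\pm i\theta$, $\theta>0$, the completion of the end is the Dehn filling along this element, with cone angle $\theta$. The same holds for the other end.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lm:walls}
Let $(\ell',\ell)$ be small, with $\ell'=2\pi i/r$ for an integer $r$, and fill the first cusp accordingly. Then $T$ becomes, after an isotopy, a totally geodesic sphere with cone points of orders $2,3,r$. If moreover $\ell$ is real and non-zero, then $P$ is isotopic to a totally geodesic surface disjoint from $T$, which meets the second end in an annulus ruled by radial segments.
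\end{lemma}

\begin{proof}
Suppose that $\ell$ is real. The holonomy of $\pi_1(P)$ is generated by elements of orders $2$ and $3$ whose product has real trace close to $\pm2$. It therefore preserves a plane $\Pi\subset\HH^3$ and its two sides, and $\Pi$ is close to the plane preserved in the complete structure.

Compose the developing map with the signed distance to $\Pi$. This defines a function on a thin collar of the part of $P$ lying in the compact core, and this function is $C^1$-close to the signed distance to $P$ for $g(0,0)$. Its zero set is an embedded totally geodesic surface, which is a small perturbation of that part of $P$. Since $\Pi$ contains the axis of $W$, this surface extends radially into the end.

The same argument applies to $T$, for any small $\ell$. In that case the invariant plane is orthogonal to the axis of $X$, and the radial extension is a meridian disc.
\end{proof}

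\subsection{Trace coordinates}

Lift the holonomies of $A,B,C$ continuously to $\SL(2,\C)$, and denote the lifts by the same letters. We choose the signs so that $\tr B=\tr ABC=1$, and so that $\tr AB=2$ at the complete structure. We have $\tr A=\tr C=0$. Set
\[x=\tr AB,\qquad y=\tr BC,\qquad z=\tr CA,\qquad w=\tr W .\]
The Fricke relation \cite{goldman} and the identity $\tr PQ+\tr PQ^{-1}=\tr P\tr Q$ in $\SL(2,\C)$ give
\begin{equation}\label{eq:fricke}
x^2+y^2+z^2+xyz=z+2,\qquad w=-x-yz .
\end{equation}
In particular the first equation also holds with $w$ in place of $x$.

At the complete structure $w=\pm2$. Moreover $yz\neq0$, because $BC$ and $CA$ have infinite order. Hence $w=2$ and $yz=-4$ there. Thus $x=2\cosh(\ell'/2)$ and $w=2\cosh(\ell/2)$ throughout the deformation.

\begin{lemma}\label{lm:U}
Let $L=e^{\ell/2}$ and $U=e^{\ell\tau}$. Then
\begin{equation}\label{eq:U}
\begin{aligned}
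(w^2-3)\,U&=1+(L-L^{-1})(Lz+y),\\
(w^2-3)\,U^{-1}&=1-(L-L^{-1})(L^{-1}z+y).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\ell\neq0$. Conjugate so that $W=\mathrm{diag}(L,L^{-1})$ and, projectively, $\mu=\mathrm{diag}(U,1)$. Write $A=\left(\begin{smallmatrix}\alpha&\beta\\ \beta'&-\alpha\end{smallmatrix}\right)$. From $\tr A^{-1}W=\tr B=1$ and $\det A=1$ we get
\[\alpha^2=\frac1{w^2-4},\qquad \beta\beta'=-\frac{w^2-3}{w^2-4}.\]
Let $A'=\mu A\mu^{-1}$. Since $\tr A_2W=\tr ABC=1$ as well, relation \eqref{eq:mu} lifts to $A'=A_2^{-1}=-A_2$. Hence
\[z=\tr AA_2=-\tr AA',\qquad y=\tr A^{-1}A_2W=\tr AA'W .\]
The diagonal entries of $AA'$ are $\alpha^2+\beta\beta'U^{-1}$ and $\alpha^2+\beta\beta'U$. Therefore $Lz+y=-(L-L^{-1})(\alpha^2+\beta\beta'U)$, which is the first formula. The second one follows by exchanging the two eigenlines.
\end{proof}

The next lemma expresses the lack of mirror symmetry.

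\begin{lemma}\label{lm:shift}
We have $0<\re\tau(0,0)<1/2$. For all large $r$, the real analytic function $\ell\mapsto\re\tau(2\pi i/r,\ell)$, for $\ell$ real near $0$, is not constant.
\end{lemma}

\begin{proof}
Expanding \eqref{eq:U} to first order in $\ell$ gives $\tau_0:=\tau(0,0)=y+z$, evaluated at the complete structure. For $x=2$, equation \eqref{eq:fricke} reads $(y+z)^2=z-2$. So $z=\tau_0^2+2$ and $y=\tau_0-z$. Substituting in $yz=-4$ and dividing by $\tau_0\neq 0$, we get
\[\tau_0^3-\tau_0^2+4\tau_0-2=0 .\]
This cubic is increasing on $\R$. Its only real root $\xi$ lies in $(0,1)$, and is irrational because it is not an integer. As $\tau_0$ is not real, $\re\tau_0=(1-\xi)/2$ is an irrational number in $(0,1/2)$.

Suppose that $\re\tau(0,\ell)$ is constant for real $\ell$. Then $U\overline U=L^{4\re\tau_0}$ for real $L$ near $1$. But $w$ is not constant on the parabola $(y+z)^2=z-2$, so $y$, $z$, $U$ and $\overline U$ are algebraic functions of the real variable $L$. This contradicts the irrationality of $\re\tau_0$. Finally, being non-constant is an open condition on $\ell'$.
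\end{proof}

\subsection{Two metrics on the same orbifold}\label{ss:two}

Fix once and for all a large $r\geq7$, so that $x=2\cos(\pi/r)$. We now omit $\ell'=2\pi i/r$ from the notation, and write $\tau(\ell)$, $g(\ell)$, and $h_\ell$ for the holonomy of $g(\ell)$ in $\PSL(2,\C)$.

By Lemma \ref{lm:shift}, the values of $\re\tau(\ell)$ for small $\ell>0$ contain an open subinterval of $(0,1/2)$. Choose a large prime $b$ and an integer $a$ with $4a\equiv b\pmod5$, so that $a/b$ lies in this interval and $a/b\neq\re\tau(0)$. Fix a small $\ell_*>0$ with $\re\tau(\ell_*)=a/b$, and set $c=|b-4a|$. Then
\begin{equation}\label{eq:ab}
0<c<b,\qquad 5\mid c,\qquad 5\nmid b .
\end{equation}

The primitive element $\gamma=\mu^bW^{-a}$ has complex length $\ell\,(b\tau(\ell)-a)$. Let $O_m$ be the closed orbifold obtained by filling the first cusp as above and the second one along $\gamma$, with a core of order $m$. For large $m$ it carries two metrics.

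\emph{The hyperbolic metric} $g_m$ is the completion of $g(\ell_m)$, where $\ell_m\to0$ is defined by
\begin{equation}\label{eq:lm}
\ell_m\,(b\tau(\ell_m)-a)=2\pi i/m .
\end{equation}

\emph{The cone metric} $g_*$ is the completion of $g(\ell_*)$. Put $\phi=\ell_*|\im\tau(\ell_*)|\in(0,\pi)$. The complex length of $\gamma$ for this metric is $\pm ib\phi$. By Lemma \ref{lm:walls}, $P$ is totally geodesic. In the universal cover of the punctured tube, its lifts are the images of one radial half-plane under the powers of $\mu$, so they are spaced by the angle $\phi$.

Let $M_0\to O_m$ be a finite manifold cover, which exists by Selberg's lemma, and let $S\subset M_0$ be the preimage of the core of the second filling. The metric $g_*$ lifts to a cone metric on $M_0$ which is smooth outside $S$. The preimage of $P$ is a system of walls, cutting a neighbourhood of each point of $S$ into $s=bm$ sectors of angle $\phi$. For $m$ large we have $s\phi>2\pi$. By Lemma \ref{lm:regular}, we obtain a folding by giving every wall the number $t>0$ of \eqref{eq:t}.

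We thus have two representations $\pi_1(M_0)\to\SO_\circ(3,2)$: the Fuchsian representation $\rho_F$ defined by $g_m$, and the holonomy $\rho_*$ of the folding of $g_*$.

\section{Galois conjugates}\label{sc:galois}

\subsection{The character conic}

Let $\cC$ be the projective closure of the conic \eqref{eq:fricke} in the coordinates $(y,z)$, with $x=2\cos(\pi/r)$. It is defined over $\Q(x)\subset\R$. Its discriminant is a non-zero multiple of $(x^2-3)^2$, so it is smooth. It has two points at infinity, where both $y$ and $z$ have simple poles. Hence $w=-x-yz$ is a function of degree $4$ on $\cC$, with double poles at infinity.

Let $p(\ell)\in\cC$ be the point defined by $h_\ell$, and set $p_m=p(\ell_m)$, $p_*=p(\ell_*)$. For an automorphism $\sigma$ of $\C$ and a representation $\rho$, we write $\sigma\rho$ for the representation obtained by applying $\sigma$ to the matrix entries.

\begin{lemma}\label{lm:determined}
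Let $\sigma$ be an automorphism of $\C$ fixing $x$. If $\sigma$ fixes $p(\ell)$, then $\sigma h_\ell$ is conjugate to $h_\ell$. Conversely, if they are conjugate on a finite index subgroup, then $\sigma$ fixes $p(\ell)$. If $p(\ell)$ is algebraic, then $h_\ell$ is conjugate into $\PSL(2,\Qb)$.
\end{lemma}

\begin{proof}
An irreducible triple $(A,B,C)$ in $\SL(2,\C)$ is determined up to conjugation by the traces of $A,B,C,AB,BC,CA,ABC$, and it can be realized over $\Qb$ if these traces are algebraic \cite{goldman}. Each stable letter of $\pi_1(O)$ conjugates a Zariski dense subgroup of $h_\ell(\pi_1(\Sigma))$ in a prescribed way. It is therefore determined by $A,B,C$, and algebraic if they are. This proves the first and last claims.

For the converse, a finite index normal subgroup has Zariski dense image, with trivial centralizer. So the conjugacy holds on the whole group. The lifts of $A,B,C$ are singled out by the non-zero traces of $B$, $AB$ and $ABC$, which are fixed by $\sigma$. Hence $\sigma$ fixes $y$ and $z$.
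\end{proof}

Let $\widehat\cC\to\cC$ be the double cover defined by $L+L^{-1}=w$. By \eqref{eq:fricke}, the product of the right-hand sides of \eqref{eq:U} is $(w^2-3)^2$. So \eqref{eq:U} defines a function $U$ on $\widehat\cC$, and the deck involution inverts both $L$ and $U$. Therefore
\[f=U^bL^{-2a}+U^{-b}L^{2a}\]
is a rational function on $\cC$, defined over $\Q(x)$. It satisfies $f(p(\ell))=2\cosh\big(\ell(b\tau(\ell)-a)\big)$. In particular $f(p_m)=2\cos(2\pi/m)$, so $p_m$ is algebraic.

\begin{lemma}\label{lm:poles}
The polar divisor of $f$ is the sum of $c$ times the two points at infinity and of $b$ times the divisor of zeros of $w^2-3$. In particular, the order of a pole of $f$ is divisible by $5$ if and only if this pole is at infinity.
\end{lemma}

\begin{proof}
At finite points $L$ is a unit, and by \eqref{eq:U} so is $U$ unless $w^2=3$. The double cover is unramified where $w^2=3$ and at infinity.

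Suppose that $w^2=3$ and that both right-hand sides of \eqref{eq:U} vanish. Adding and subtracting them gives $z=2$ and $y=-w$. Then $x=-w-yz=w$, which is impossible since $x^2\neq3$. So one of them is non-zero, and $U$ or $U^{-1}$ has a pole whose order is the vanishing order of $w^2-3$.

At a point at infinity, choose the branch on which $L$ has a double pole. The first right-hand side of \eqref{eq:U} has a pole of order $5$, and $w^2-3$ has a pole of order $4$. So $U$ has a simple pole, and $U^bL^{-2a}$ has valuation $4a-b=\pm c$.

The last claim follows from \eqref{eq:ab}, since the zeros of $w^2-3$ have order at most $4$.
\end{proof}

\subsection{The folded representation}

For a number field $F$, let $F^c$ be the field generated by $F$ and all roots of unity.

\begin{lemma}\label{lm:real}
There is a number field $F_0$, independent of $m$ and $M_0$, with the following property. After a suitable conjugation of $\rho_*$, the representation $\sigma\rho_*$ is real for every automorphism $\sigma$ of $\C$ fixing $F_0^c$ pointwise.
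\end{lemma}

\begin{proof}
Consider the set of $p\in\cC(\C)$ with $w(p)\in\R$ and $f(p)\in[-2,2]$. It is semialgebraic over the real algebraic numbers. Near $p_*$ the parameter $\ell$ is a local coordinate on $\cC$, and this set is given by $\ell\in\R$, $\re\tau(\ell)=a/b$. By Lemma \ref{lm:shift}, $p_*$ is an isolated point of it. Hence $p_*$ is algebraic.

By Lemma \ref{lm:determined}, we may assume that the holonomy $\pi_1(O)\to\SO_\circ(3,1)$ of $g(\ell_*)$ has entries in a real number field $F_0$. Enlarge $F_0$ by real algebraic numbers, so that it contains $\cos\phi$ and the coordinates of a unit normal to the plane $\Pi$ preserved by $\pi_1(P)$. The developed walls are the images of $\Pi$ under the holonomy. So by \eqref{eq:bending}, the entries of $\rho_*$ lie in $F_0(\cosh t,\sinh t)$.

By \eqref{eq:t}, $\cosh t\in F_0(\cos\frac{2\pi}s)\subset F_0^c$. Thus $\sigma$ fixes $\cosh t$ and sends $\sinh t$ to $\pm\sinh t$.
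\end{proof}

\subsection{The hyperbolic representation}

We use the cyclotomic Hilbert irreducibility theorem of Dvornicich and Zannier \cite{DZ}, in the form given in \cite[Proposition 2.1 and Theorem 2.1]{zannier}.

\begin{theorem}[Dvornicich--Zannier]\label{tm:DZ}
Let $\cY$ be a geometrically irreducible curve over a number field $F$. Let $G\in F(\cY)$ be a non-constant function which is not a proper power in $\Qb(\cY)$. Then, for all but finitely many points $\eta\in\cY(\Qb)$ at which $G$ is a root of unity, $[F^c(\eta):F^c]=\deg G$.
\end{theorem}

\begin{prop}\label{pr:galois}
For all sufficiently large $m$, there is an automorphism $\sigma$ of $\C$ which fixes $x$, $p_m$ and every element of $F_0^c$, but does not fix the complex conjugate point $\overline{p_m}$.
\end{prop}

\begin{proof}
The point $\eta_m=(p_m,\overline{p_m},e^{2\pi i/m})$ lies on the curve
\[\{(p,p',E)\in\cC\times\cC\times\C^*\mid f(p)=f(p')=E+E^{-1}\}.\]
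On each of its finitely many irreducible components, write $E=G^\lambda$ with $G$ a rational function and $\lambda\geq1$ maximal. Let $F$ be a Galois number field containing $F_0$ and $x$, over which these components and these functions are defined. Let $K=F^c$. It is enough to prove that $\overline{p_m}$ is not defined over $K(p_m)$ when $m$ is large, since automorphisms of $\Qb$ extend to $\C$.

Suppose the contrary for infinitely many $m$. As $K$ is stable under complex conjugation, we have $K(p_m)=K(\overline{p_m})=K(\eta_m)$ for these $m$. We may assume that the corresponding points $\eta_m$ are smooth points of one component. Let $\cY$ be its smooth projective model. We regard $p,p'$ as maps $\cY\to\cC$.

\emph{Step 1: $\Qb(\cY)=\Qb(p,G)=\Qb(p',G)$.} The value $G(\eta_m)$ is a root of unity, so it lies in $K$. By Theorem \ref{tm:DZ}, for almost all of our $m$,
\[[\Qb(\cY):\Qb(G)]=[K(\eta_m):K]=[K(p_m):K]\le[\Qb(p,G):\Qb(G)].\]
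The last inequality holds because $(p_m,G(\eta_m))$ lies in a fibre of $G$ on the image of $\cY$ under $(p,G)$, and this fibre is defined over $K$. Hence $\Qb(\cY)=\Qb(p,G)$. The same argument applies to $p'$.

\emph{Step 2: $p$ and $p'$ are at infinity at the same points of $\cY$.} Let $\eta\in\cY$ be a pole of $f=f(p)=f(p')$. Let $o(\eta)$ and $o'(\eta)$ be the orders of the poles of $f$ on $\cC$ at $p(\eta)$ and $p'(\eta)$. Over $f=\infty$, the extension $\Qb(E)/\Qb(f)$ is unramified, and $\Qb(G)/\Qb(f)$ has ramification index $\lambda$. In characteristic zero, the ramification index in a compositum is the least common multiple of the indices in the factors (Abhyankar's lemma). Computing the order of $f$ at $\eta$ from $\Qb(\cY)=\Qb(p,p',E)$ and from Step 1, we get
\begin{equation}\label{eq:lcm}
\lcm\big(o(\eta),o'(\eta)\big)=\lcm\big(o(\eta),\lambda\big)=\lcm\big(o'(\eta),\lambda\big).
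\end{equation}

By Lemma \ref{lm:poles}, the points at infinity account for a proportion $2c/(2c+8b)<1/2$ of the polar divisor of $f$ on $\cC$. This proportion is preserved under pull-back by $p$ and by $p'$. So there is a pole $\eta$ at which neither $p$ nor $p'$ is at infinity. There $5$ divides neither $o(\eta)$ nor $o'(\eta)$, and \eqref{eq:lcm} gives $5\nmid\lambda$. Applying \eqref{eq:lcm} again, we see that at every pole, $5\mid o(\eta)$ if and only if $5\mid o'(\eta)$. Lemma \ref{lm:poles} gives the claim.

\emph{Step 3: conclusion.} By Step 2 and Lemma \ref{lm:poles}, the functions $w(p)^2-3$ and $w(p')^2-3$ have the same divisor on $\cY$. Indeed, the valuation of each of them is $-v(f)/b$ at the poles of $f$ where $p$ is finite, $4v(f)/c$ at the other poles, and $0$ elsewhere. Their ratio is therefore constant. Since $w(p_m)\to2$, this constant is $1$.

So $w(p_m)^2=2+2\cosh\ell_m$ is real for infinitely many $m$. As $\ell_m$ is small, $\ell_m^2$ is real for these $m$. By \eqref{eq:lm}, $(b\tau(\ell_m)-a)^2$ is then real, and so is its limit $(b\tau(0)-a)^2$. This is a contradiction: $b\tau(0)-a$ is not real by Theorem \ref{tm:dehn}, and it is not purely imaginary by the choice of $a/b$.
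\end{proof}

\section{Exotic spacetimes in dimension 3+1}\label{sc:exotic}

\subsection{Volumes of representations}

Let $M$ be a closed oriented $3$-manifold and $\rho:\pi_1(M)\to\GL(n,\C)$ a representation. Choose a Hermitian metric $H$ on the associated flat bundle. Set $\omega=H^{-1}dH$ in flat trivializations, and
\begin{equation}\label{eq:vol}
\vol(\rho)=\kappa_0\int_M\im\tr(\omega\wedge\omega\wedge\omega).
\end{equation}
The universal constant $\kappa_0$ is chosen so that, for $\SL(2,\C)$, this is the integral of the pull-back of the volume form of $\HH^3$ by an equivariant map. This is the Borel invariant of $\rho$. We need three properties.

\begin{enumerate}
\item[(V1)] The number $\vol(\rho)$ does not depend on $H$, and is constant on each connected component of $\Hom(\pi_1(M),\GL(n,\C))$; see \cite{CS} and \cite[Section I]{BL}.
\item[(V2)] It is additive under direct sums, is multiplied by the degree in a finite cover, and satisfies $\vol(\overline\rho)=-\vol(\rho)$. In particular it vanishes for real representations. If $\rho,\rho'$ have ranks $n,n'$, then $\vol(\rho\otimes\rho')=n'\vol(\rho)+n\vol(\rho')$. All this follows directly from \eqref{eq:vol}.
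\item[(V3)] Let $M$ be hyperbolic, and let $h$ be a lift of its holonomy to $\SL(2,\C)$, so that $\vol(h)=\Vol(M)$. Then every $h':\pi_1(M)\to\SL(2,\C)$ satisfies $\vol(h')\geq-\Vol(M)$, with equality only if $h'$ is projectively conjugate to $\overline h$. This is the volume rigidity theorem of Gromov, Thurston and Goldman \cite[Theorem 6.1]{dunfield}, combined with Mostow rigidity.
\end{enumerate}

\begin{lemma}\label{lm:invariant}
For every automorphism $\sigma$ of $\C$, the function $\vol_\sigma(\rho)=\vol(\sigma\rho)$ is constant on each connected component of $\Hom(\pi_1(M),\GL(n,\C))$.
\end{lemma}

\begin{proof}
This variety is defined over $\Q$, so $\sigma$ acts on it by a homeomorphism for the Zariski topology. The connected components of a complex variety are the same for the Zariski topology and for the usual one. Hence $\sigma$ permutes them, and (V1) applies.
\end{proof}

\subsection{Separating the components}

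Fix $m$ large, a cover $M_0\to O_m$ as in Section \ref{ss:two}, and an automorphism $\sigma$ given by Proposition \ref{pr:galois}.

\begin{prop}\label{pr:separate}
We have $\vol_\sigma(\rho_*)=0$ and $\vol_\sigma(\rho_F)>0$.
\end{prop}

\begin{proof}
The first claim follows from Lemma \ref{lm:real} and (V2).

Let $h:\pi_1(M_0)\to\SL(2,\C)$ lift the holonomy of $g_m$. The representation $\R^{3,1}$ is the space of Hermitian $2\times2$ matrices, so $\rho_F$ is conjugate over $\C$ to $(h\otimes\overline h)\oplus1$. By (V2),
\[\vol_\sigma(\rho_F)=2\vol(\sigma h)+2\vol(\sigma\overline h).\]
Since $\sigma$ fixes $p_m$, Lemma \ref{lm:determined} shows that $\sigma h$ is projectively conjugate to $h$. So $\vol(\sigma h)=\Vol(M_0)$. Since $\sigma$ does not fix $\overline{p_m}$, the same lemma, applied to the conjugate of $\sigma$ by complex conjugation, shows that $\sigma\overline h$ is not projectively conjugate to $\overline h$. By (V3), $\vol(\sigma\overline h)>-\Vol(M_0)$.
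\end{proof}

This already proves Theorem \ref{tm:exotic} for $q=1$. To obtain more components, we combine the two metrics along the rigid surface $T$.

\begin{proof}[Proof of Theorem \ref{tm:exotic}]
By Lemma \ref{lm:walls}, $T\subset O_m$ is totally geodesic for both $g_m$ and $g_*$, and in the second case it is disjoint from the walls and from their boundary. A sphere with three cone points has a unique hyperbolic structure. After an isotopy, we may therefore assume that $g_m$ and $g_*$ coincide on a collar of $T$.

Let $\widetilde T\subset M_0$ be the preimage of $T$, with the induced coorientation. Since $T$ is non-separating, intersection with $\widetilde T$ defines a non-zero homomorphism $\pi_1(M_0)\to\Z$. Increasing $q$ if necessary, we may assume that it is surjective modulo $q$. Let $M$ be the corresponding cyclic cover of degree $q$. It is made of $q$ copies of $M_0$ cut open along $\widetilde T$.

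For $0\le j\le q$, put the metric $g_*$ on $j$ of these copies and the metric $g_m$ on the others. This is a cone metric on $M$, with a system of walls contained in the first $j$ copies. Giving each wall the number $t>0$ defines a folding. By Proposition \ref{pr:folding}, we get a quasifuchsian AdS spacetime $N_j$ whose convex core has this cone-manifold as its future boundary. Let $\rho_j$ be its holonomy. For $j=0$ the metric is smooth and $N_0$ is Fuchsian. For $j\geq1$ the cone angle is $s\phi>2\pi$. This proves (1).

The flat bundles of $\rho_*$ and $\rho_F$ over $M_0$ are identified over the collar of $\widetilde T$, where the two spacelike structures coincide. The flat bundle of $\rho_j$ is obtained by gluing $j$ copies of the first one and $q-j$ copies of the second one through this identification. The same description holds after applying $\sigma$ to all transition matrices. Choose Hermitian metrics on the flat bundles of $\sigma\rho_*$ and $\sigma\rho_F$ which agree near $\widetilde T$. They glue to a metric on the flat bundle of $\sigma\rho_j$, and \eqref{eq:vol} gives
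\[\vol_\sigma(\rho_j)=j\vol_\sigma(\rho_*)+(q-j)\vol_\sigma(\rho_F)=(q-j)\vol_\sigma(\rho_F).\]
By Proposition \ref{pr:separate}, these $q+1$ numbers are distinct. By (V2), they are unchanged by the inclusion $\GL(5,\C)\subset\GL(n,\C)$, and they are multiplied by the index when we restrict to a finite index subgroup. Lemma \ref{lm:invariant} now gives (2).
\end{proof}

\end{document}
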